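# The Körner–Marton Problem with Asymmetric Sources

Claude

*Autonomous unpublished manuscript*

**Abstract**

In the Körner–Marton problem, two encoders observe correlated sources and a decoder must recover their modulo sum $Z$. Linear codes achieve the sum rate $2H(Z)$. Where this beats Slepian–Wolf coding, it has been proved optimal only when $Z$ is independent of one of the sources, a condition of measure zero. In this paper, we prove that $2H(Z)$ is the exact minimum sum rate on two open sets of sources over every finite field. One set surrounds the nondegenerate doubly symmetric sources. The other consists of strongly correlated sources with arbitrary positive marginals. The converse applies to all codes, and works by showing that an efficient encoder must be nearly additive. We also determine exactly which doubly symmetric sources of full support modulo a prime power admit the sum rate $2H(Z)$. In particular, the Körner–Marton theorem does not extend to addition modulo $4$.

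## I. INTRODUCTION

A receiver often needs only a function of data held at several terminals. Random binning can deliver all of the data, but a code whose algebraic structure matches the function may be much cheaper. It is therefore important to know when such a code is the best possible one.

The basic instance is due to Körner and Marton [1]. Two encoders observe binary sources $X$ and $Y$, and the decoder wants $Z=X\oplus Y$. If both encoders use the same linear map, each needs only the rate $H(Z)$. For a doubly symmetric source this meets the cut-set bound. For general binary sources, even the minimum sum rate has been open since 1979.

Reference [2] combines linear and random coding to enlarge the achievable region, and [3] examines the sum rate of that scheme. Reference [4] studies the condition under which structured coding improves on random coding. The strongest converse known to us is that of Nair and Wang [5], whose sum rate form is

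$$R_1+R_2\ge H(X,Y)+\min_{U-X-Y}\{H(Z|U)-H(Y|U)\},\tag{1}$$

together with its mirror image. A constant $U$ shows that the right side of (1) is at most $2H(Z)-I(Y;Z)$. Hence these bounds can establish the value $2H(Z)$ only if $Z$ is independent of $X$ or of $Y$. For sums modulo a prime power, [6] and [7] give achievable rates that can exceed $H(Z)$ even for doubly symmetric sources. We know of no earlier proof that such an excess is necessary for arbitrary codes.

In this work, we prove $R_1+R_2\ge 2H(Z)$ on open sets of sources, on which these earlier bounds are loose almost everywhere. We also characterize when the excess modulo a prime power is unavoidable. We do not solve the problem for every source, and the neighborhoods that our constants give are small.

Part of our argument resembles a device that He and Yener [8, Lemma 3] use for secrecy in the many-to-one interference channel. A uniform group element perfectly hides whatever is added to it. When a channel falls short of this ideal, they adjoin a side variable that restores it, and then pay the entropy of that variable. We treat asymmetry of the source with a side variable that reveals a sparse set of coordinates.

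Paying the entropy of the side variable suffices for the prime power result. For asymmetric sources it would leave a gap proportional to the block length. We instead bound the cost by a small fraction of the information that the encoders leak about their inputs. That leakage is in turn bounded by a multiple of the excess of the sum rate over $2H(Z)$, so the excess cannot be negative. The way we derive and use additivity is related to self-correction in linearity testing [9] and to entropic sumset arguments [10].

Section II gives the model and Section III the results. Section IV recalls the achievable scheme. Section V proves the converses, and Section VI concludes.

## II. THE MODULO-SUM PROBLEM

### A. Model

Let $G$ be a finite Abelian group with $|G|\ge2$, and let $u$ be its uniform law. The source $(X,Y)$ has law $P$ on $G^2$, and the decoder wants

$$Z=X-Y.\tag{2}$$

Replacing $Y$ by $-Y$ turns this into the sum. Bold letters denote sequences of length $n$ whose coordinates are i.i.d. copies of the corresponding variables. The encoders send $M_1=f(\mathbf X)$ and $M_2=g(\mathbf Y)$, where $f$ and $g$ are arbitrary maps.

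The source is *doubly symmetric* if $Y$ is uniform and independent of $Z$. We write

$$\delta=\Pr(X\ne Y),\qquad P_{\min}=\min_{x,y}P(x,y),\tag{3}$$

and let $\beta>0$ be a lower bound on all entries of the marginals $P_X$ and $P_Y$.

### B. Metric

A pair $(R_1,R_2)$ is achievable if some sequence of codes has asymptotic rates at most $R_1$ and $R_2$, and recovers $\mathbf Z$ from $(M_1,M_2)$ with vanishing error probability. The achievable region is closed. Let $R_\Sigma$ be the minimum of $R_1+R_2$ over it.

For $0<\mu\le1$, we say that $P$ satisfies the *corner bound with parameter $\mu$* if every achievable pair obeys

$$R_1+\lambda R_2\ge(1+\lambda)H(Z)\quad\text{for all }\lambda\in[\mu,1/\mu].\tag{4}$$

## III. MAIN RESULTS

**1) *Lower Bounds:***

*Theorem 1:* Let $P_0$ be doubly symmetric. Suppose that its law of $Z$ has full support and no vanishing Fourier coefficient. For every $\mu\in(0,1]$, all sources in some open neighborhood of $P_0$ satisfy (4).

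*Theorem 2:* For every $G$ and $\beta>0$ there is a constant $C$ with the following property. If the marginals of $P$ are at least $\beta$, $P_{\min}>0$, and

$$\mu:=C\,\delta^{4/3}/P_{\min}\le1,\tag{5}$$

then $P$ satisfies (4).

Both theorems are proved in Section V.

**2) *Exact Sum Rate:***

*Corollary 1:* Let $G$ be the additive group of a finite field. For every source covered by Theorem 1 or Theorem 2,

$$R_\Sigma=2H(Z),\tag{6}$$

and $(H(Z),H(Z))$ minimizes every weighted sum in (4).

*Proof:* Lemma 1 below achieves this pair, and it meets (4) with equality. ∎

For binary sources, Theorem 1 applies around every doubly symmetric source whose crossover probability is not $0$, $1/2$ or $1$. As an example of Theorem 2, take

$$P(0,1)=\delta/3,\quad P(1,0)=2\delta/3,\quad P(0,0)=P(1,1)=(1-\delta)/2.$$

Then (6) holds for all sufficiently small $\delta>0$, whereas (1) and its mirror image fall short by at least $0.08\,\delta$ bits.

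*Remark 1:* The Fourier condition cannot simply be dropped. If $X$ is a slightly biased bit and $Y$ is an independent uniform bit, then $R_\Sigma\le H(X,Y)<2H(Z)$. □

**3) *Prime Power Moduli:***

*Theorem 3:* Let $G=\mathbb Z_{p^r}$ with $p$ prime, and let $P$ be doubly symmetric with full support. Then $R_\Sigma=2H(Z)$ if

$$H(Z\mid Z\bmod p^i)\le\Big(1-\frac ir\Big)H(Z),\qquad 0\le i<r.\tag{7}$$

Otherwise, $R_\Sigma>2H(Z)$.

For instance, (7) fails on $\mathbb Z_4$ when $P_Z=(0.49,0.01,0.49,0.01)$.

## IV. ACHIEVABLE SCHEME

The scheme is known, and we include the short argument for completeness.

*Lemma 1:* [1], [6] The pair $(H(Z),H(Z))$ is achievable over a finite field. It is achievable over $\mathbb Z_{p^r}$ if (7) holds.

*Proof:* Both encoders apply the same uniformly random matrix of rate $R>H(Z)$. The decoder subtracts the two outputs and looks for a unique typical sequence with that image.

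Over a field, each of the $2^{nH(Z)+o(n)}$ competitors has the same image as $\mathbf Z$ with probability $2^{-nR}$. Over $\mathbb Z_{p^r}$, consider the competitors that agree with $\mathbf Z$ modulo $p^i$ but not modulo $p^{i+1}$. There are at most $2^{nH(Z|Z\bmod p^i)+o(n)}$ of them, and each collides with probability $2^{-n(1-i/r)R}$. In both cases the union bound tends to zero. ∎

## V. LOWER BOUND ON THE SUM RATE

### A. Some Results on Sparse Side Information

Let $[\boldsymbol\Omega]_t$ be the sequence obtained by keeping each coordinate of $\boldsymbol\Omega$ independently with probability $t$ and erasing the others. The erasure pattern is independent of all other variables.

We call $T$ *$\alpha$-weak about $\Omega$ given $C$* if, for each value $c$, there is a law $\rho_c$ such that

$$P_{T|\Omega=\omega,C=c}\ge(1-\alpha)\rho_c\quad\text{for all possible }\omega.\tag{8}$$

We omit $C$ when it is constant. The next lemma collects standard facts. Part (b) is a Han–Shearer inequality, and part (c) is the usual tensorization of a channel comparison [11].

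*Lemma 2:*

(a) Under (8), $\mathbf T$ can be generated from $(\mathbf C,[\boldsymbol\Omega]_\alpha)$ and independent randomness.

(b) If $F$ is a function of $(\mathbf C,\boldsymbol\Omega)$ and $\xi\le t$, then

$$I(F;[\boldsymbol\Omega]_\xi|\mathbf C)\le(\xi/t)\,I(F;[\boldsymbol\Omega]_t|\mathbf C).$$

(c) Suppose $I(U;B)\ge\tau I(U;\Omega)$ for all Markov chains $U-\Omega-B$. Then $I(F;\mathbf B)\ge I(F;[\boldsymbol\Omega]_\tau)$ for every function $F$ of $\boldsymbol\Omega$.

*Proof:* For (a), draw from $\rho_c$ at erased coordinates, and from the normalized remainder in (8) elsewhere.

For (b), fix a set $J$ of coordinates. The $\Omega_i$ are independent given $\mathbf C$, so for $J'\subseteq J$,

$$I(F;\Omega_{J'}|\mathbf C)\le\sum_{i\in J'}I(F,\Omega_{\{j\in J:j<i\}};\Omega_i|\mathbf C),$$

with equality when $J'=J$. Retain each element of $J$ with probability $\xi/t$, and average over $J'$ and $J$.

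For (c), put $\mathbf E=[\boldsymbol\Omega]_\tau$ and $U_i=(F,B^{i-1},E_{i+1}^n)$. Telescoping gives

$$I(F;\mathbf B)-I(F;\mathbf E)=\sum_i\big(I(U_i;B_i)-\tau I(U_i;\Omega_i)\big)\ge0.\qquad∎$$

The following lemma removes sparse side information without charging its entropy.

*Lemma 3:* If $F$ and $K$ are functions of $(\mathbf C,\boldsymbol\Omega)$ and $\xi\le t/16$, then

$$H(F|K,\mathbf C)\le\tfrac{16}{15}H(F|K,\mathbf C,[\boldsymbol\Omega]_\xi)+\tfrac1{15}I(K;\mathbf C,[\boldsymbol\Omega]_t).\tag{9}$$

*Proof:* By Lemma 2(b),

$$I(F;[\boldsymbol\Omega]_\xi|K,\mathbf C)\le\tfrac1{16}I(F,K;[\boldsymbol\Omega]_t|\mathbf C)\le\tfrac1{16}\big(I(K;\mathbf C,[\boldsymbol\Omega]_t)+H(F|K,\mathbf C)\big).$$

Rearranging gives (9). ∎

*Lemma 4:* Let $\mathbf W_1$ and $\mathbf W_2$ be independent given $S$. Let $K=(K_1,K_2)$, where $K_i$ is a function of $\mathbf W_i$. Then, for any $F$,

$$H(F|K,S)\le H(F|\mathbf W_1,K_2,S)+H(F|K_1,\mathbf W_2,S),\tag{10}$$

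$$I(K;S)\le I(K_1;S)+I(K_2;S).\tag{11}$$

*Proof:* The two sequences remain independent given $(K,S)$. Hence

$$I(F;\mathbf W_1|K,S)\le I(F,\mathbf W_2;\mathbf W_1|K,S)\le H(F|\mathbf W_2,K,S),$$

which is (10). Inequality (11) follows from $H(K|S)=H(K_1|S)+H(K_2|S)$. ∎

### B. Layered Translation of an Encoder Input

Fix a code and define

$$\nu=H(\mathbf Z|M_1,M_2),\qquad e_i=H(M_i)-nH(Z)+\nu,\qquad e=e_1+e_2,$$

$$s=H(M_1|M_2,\mathbf Z)+H(M_2|M_1,\mathbf Z),$$

$$L_1(t)=I(M_1;[\mathbf X]_t),\qquad L_2(t)=I(M_2;[\mathbf Y]_t).$$

Thus $e$ measures the excess sum rate, and $L_i$ measures the leakage of encoder $i$. By Fano's inequality, $\nu=o(n)$ for a reliable sequence of codes.

From now on, let $Z$ be $\eta_0$-weak about $X$ and also about $Y$.

*Lemma 5:* We have $e_1\ge-L_2(\eta_0)$, $e_2\ge-L_1(\eta_0)$, and

$$s\le e+L_1(\eta_0)+L_2(\eta_0).\tag{12}$$

*Proof:* The chain rule gives

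$$H(M_1)\ge H(M_1|M_2)=nH(Z)-I(M_2;\mathbf Z)+H(M_1|M_2,\mathbf Z)-\nu.$$

Lemma 2(a) gives $I(M_2;\mathbf Z)\le L_2(\eta_0)$. Hence $e_1\ge H(M_1|M_2,\mathbf Z)-L_2(\eta_0)$. This inequality and its mirror image imply all three claims. ∎

When $s$ is small, either message nearly determines the other once the difference of the inputs is known. We now extend this property from the source pair to other couplings.

*Lemma 6:* Let $W'\sim P_X$. Let $(W,\phi)$ be such that either $W\sim P_X$ and $\phi=f$, or $W\sim P_Y$ and $\phi=g$. Suppose $0<\sigma\le P_{\min}$ and $\gamma:=2\eta_0+\sigma<1$. If the positive integer $k$ satisfies

$$\min\{1,(\Pr(W\ne W')+\delta)/\beta\}\le k\sigma,\tag{13}$$

then

$$H\big(f(\mathbf W')\,\big|\,\phi(\mathbf W),\mathbf W'-\mathbf W,[\mathbf W]_\gamma\big)\le(k+1)s.\tag{14}$$

*Proof:* First let $W\sim P_X$ and $\phi=f$. We describe one coordinate of an i.i.d. construction.

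Choose a layer $J$ independently and uniformly from $\{1,\dots,k\}$. Set $W_j=W'$ if $J\le j$, and $W_j=W$ otherwise. Then $W_0=W$, $W_k=W'$, and every $W_j$ has law $P_X$. Let $\mathcal A_j=\{J=j,\,W\ne W'\}$. Since $W$ and $W'$ have the same law,

$$\Pr(\mathcal A_j|W_{j-1}=w)=\Pr(\mathcal A_j|W_j=w)=\frac{\Pr(W'\ne W|W=w)}k=:\alpha_w\le\sigma.$$

On $\mathcal A_j$, draw $D_j$ uniformly. Off $\mathcal A_j$, where $W_{j-1}=W_j=w$, draw $D_j$ from

$$Q_w=\frac{P_{Z|X=w}-\alpha_wu}{1-\alpha_w}.$$

Put $Y_j=W_{j-1}-D_j$. On $\mathcal A_j$, the uniform summand makes $Y_j$ uniform and independent of $(W,W')$. Therefore both $(W_{j-1},Y_j)$ and $(W_j,Y_j)$ have exactly the law $P$.

Every $Q_w$ dominates the vector $\min_{w'}P_{Z|X=w'}-\sigma u$, which is nonnegative and has mass at least $1-\eta_0-\sigma$. Consequently, all of $\mathbf D_1,\dots,\mathbf D_k$ can be generated from $\mathbf W'-\mathbf W$, a single observation $[\mathbf W]_{\eta_0+\sigma}$, and independent randomness that includes $\mathbf J$. Denote these data by $S$.

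The differences $\mathbf W_{j-1}-\mathbf Y_j$ and $\mathbf W_j-\mathbf Y_j$ are functions of $S$. Hence

$$\begin{aligned}H(f(\mathbf W_j)|f(\mathbf W_{j-1}),S)\le{}&H(g(\mathbf Y_j)|f(\mathbf W_{j-1}),\mathbf W_{j-1}-\mathbf Y_j)\\&+H(f(\mathbf W_j)|g(\mathbf Y_j),\mathbf W_j-\mathbf Y_j)=s.\end{aligned}$$

Sum over $j$ and drop the independent randomness from the conditioning. This proves (14) with the better parameters $ks$ and $\eta_0+\sigma$.

Now let $W\sim P_Y$ and $\phi=g$. Draw $D$ from $P_{Z|Y=W}$, independently of $W'$ given $W$, and put $\tilde W=W+D$. The sequence $\mathbf D$ can be generated from $[\mathbf W]_{\eta_0}$, and $H(f(\tilde{\mathbf W})|g(\mathbf W),\mathbf D)\le s$. Since $\Pr(\tilde W\ne W')\le\Pr(W\ne W')+\delta$, the construction above applies to $(\tilde W,W')$ with the same $k$ and an independent erasure pattern. The two patterns together have density at most $\gamma$, which proves (14). ∎

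### C. A Single-Letter Condition for the Corner Bound

An *extension* of the source is a pair $(A,B)$ of $G$-valued variables jointly distributed with $(X,Y)$. We associate with it

$$X'=B+Z,\qquad V=X'+Y-A=X+B-A.\tag{15}$$

It is *admissible* with parameters $(\tau,t,\eta,\kappa)$, where $0<2t\le\tau\le1$, if the following conditions hold.

1) $(A,B)$ is independent of $Z$, and both $X'$ and $V$ have law $P_X$.
2) $I(U;B)\ge\tau I(U;X')$ for all Markov chains $U-X'-B$.
3) $A$ is $(\tau-2t)$-weak about $X'$. The pair $(A,B)$ is $(\tau-2t)$-weak about $Y$, and also about $V$.
4) $Z$ is $\eta$-weak about $Y$ given $(A,B)$.
5) There is an event $\mathcal G$, possibly using extra randomness, such that $\Pr(\mathcal G|A,X',Y)\ge1-\eta$, and $X'$ and $Y$ are independent given $A$ and $\mathcal G$.
6) $\min\{1,(\Pr(Y\ne A)+\Pr(B\ne A)+2\delta)/\beta\}\le\kappa$.

*Lemma 7:* Suppose that $(X,Y)$ and $(Y,X)$ both have admissible extensions with parameters $(\tau,t,\eta,\kappa)$. Let $0<\sigma\le P_{\min}$, $k=\lceil\kappa/\sigma\rceil$ and $0<\mu\le1$. If

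$$\xi:=\eta+2\eta_0+\sigma\le t/16\qquad\text{and}\qquad32(k+1)\eta_0/\tau\le\mu,\tag{16}$$

then $P$ satisfies (4).

*Remark 2:* The cut-set argument gives $\mathbf Y$ to the decoder and thereby loses $nI(Y;Z)$. We give it $(\mathbf A,\mathbf B)$, which says nothing about $\mathbf Z$. Approximate additivity then converts $f(\mathbf B+\mathbf Z)$ into the actual message $f(\mathbf X)$, by way of $f(\mathbf V)$. □

*Proof:* Put $\Gamma=L_1(\tau)+L_2(\tau)$. By conditions 1 and 6, Lemma 6 applies to each of the pairs $(X',V)$, $(Y,V)$ and $(V,X)$. Their differences are $Y-A$, $X'-A$ and $A-B$, respectively.

*Step 1: recovering $f(\mathbf V)$.* Let $\Omega=(A,X',Y)$ and $K=(f(\mathbf X'),g(\mathbf Y))$. Let $T$ be an erasure on $\mathcal G$, and let $T=\Omega$ otherwise. For any density $d$, condition 5 makes $\mathbf X'$ and $\mathbf Y$ independent given

$$S_d=(\mathbf A,\mathbf T,[\boldsymbol\Omega]_d).$$

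By (10) and two applications of Lemma 6,

$$H(f(\mathbf V)|K,S_\gamma)\le2(k+1)s.$$

Each coordinate of $(\mathbf T,[\boldsymbol\Omega]_\gamma)$ is fully erased with conditional probability at least $1-\eta-\gamma=1-\xi$. Hence Lemma 2(a) gives

$$H(f(\mathbf V)|K,\mathbf A,[\boldsymbol\Omega]_\xi)\le2(k+1)s.\tag{17}$$

Since $\eta\le t$, we have $(1-\eta)(1-t)(1-\tau+2t)\ge1-\tau$. By condition 3, each coordinate of $S_t$ is therefore $\tau$-weak about $X'$, and also about $Y$. Using (11) and Lemma 2(a),

$$I(K;\mathbf A,[\boldsymbol\Omega]_t)\le I(K;S_t)\le\Gamma.\tag{18}$$

Substituting (17) and (18) into Lemma 3 yields

$$H(f(\mathbf V)|f(\mathbf X'),g(\mathbf Y),\mathbf A)\le\tfrac{32}{15}(k+1)s+\tfrac1{15}\Gamma.\tag{19}$$

*Step 2: recovering $f(\mathbf X)$.* Lemma 6 gives

$$H(f(\mathbf X)|f(\mathbf V),\mathbf A,\mathbf B,[\mathbf V]_\xi)\le(k+1)s.$$

Condition 3 and Lemma 2(a) give $I(f(\mathbf V);\mathbf A,\mathbf B,[\mathbf V]_t)\le L_1(\tau)$. By Lemma 3,

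$$H(f(\mathbf X)|f(\mathbf V),\mathbf A,\mathbf B)\le\tfrac{16}{15}(k+1)s+\tfrac1{15}\Gamma.\tag{20}$$

*Step 3: bounding the leakage.* By conditions 4 and 3 and Lemma 2(a), (b),

$$I(\mathbf Z;g(\mathbf Y)|\mathbf A,\mathbf B)\le\frac\eta t\,I(g(\mathbf Y);[\mathbf Y]_t|\mathbf A,\mathbf B)\le\tfrac1{16}\Gamma.\tag{21}$$

By condition 2 and Lemma 2(c),

$$H(f(\mathbf X')|\mathbf B)\le H(M_1)-L_1(\tau).\tag{22}$$

Since $(A,B)$ is independent of $Z$, the chain rule gives

$$\begin{aligned}nH(Z)\le{}&I(\mathbf Z;g(\mathbf Y)|\mathbf A,\mathbf B)+H(f(\mathbf X')|\mathbf B)\\&+H(f(\mathbf V)|f(\mathbf X'),g(\mathbf Y),\mathbf A)+H(f(\mathbf X)|f(\mathbf V),\mathbf A,\mathbf B)+\nu.\end{aligned}\tag{23}$$

Inserting (19)–(22) and rounding the constants upward, we obtain

$$L_1(\tau)\le e_1+\tfrac72(k+1)s+\tfrac14\Gamma.$$

The extension of $(Y,X)$ gives the corresponding bound on $L_2(\tau)$. Their sum is

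$$\tfrac12\Gamma\le e+7(k+1)s.\tag{24}$$

*Step 4: closing the inequalities.* By (12) and Lemma 2(b), $s\le e+(\eta_0/\tau)\Gamma$. By (16), $7(k+1)\eta_0/\tau\le1/4$. Thus (24) implies

$$0\le\tfrac14\Gamma\le(7k+8)e.$$

Hence $e\ge0$ and $\Gamma\le32(k+1)e$. Lemma 5 now gives

$$e_i\ge-(\eta_0/\tau)\Gamma\ge-\mu e,\qquad i=1,2.$$

Nonnegative combinations of $(1+\mu)e_1+\mu e_2\ge0$ and $\mu e_1+(1+\mu)e_2\ge0$ give $e_1+\lambda e_2\ge0$ for every $\lambda\in[\mu,1/\mu]$. Dividing by $n$ and letting $n\to\infty$ proves (4). ∎

### D. Proofs of the Theorems

For Theorems 1 and 2, it remains to construct extensions. The hypotheses are invariant under exchanging $X$ and $Y$, so we describe only one of the two extensions. Let $\mathsf K$ be the channel from $X'$ to $B$. Condition 2 holds whenever

$$D(\rho\mathsf K\,\|\,P_X\mathsf K)\ge\tau D(\rho\,\|\,P_X)\quad\text{for all laws }\rho.\tag{25}$$

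*Proof of Theorem 1:* For $P$ near $P_0$, convolution with $P_Z$ is invertible. The solution $P_B$ of $P_B*P_Z=P_X$ tends to $u$ as $P\to P_0$, so it is a probability law near $P_0$. Set $A=0$ and define

$$\Pr(Y=y,Z=z,B=b)=\frac{P_Z(z)}{|G|}\Big(P_{Y|Z}(y|z)+P_B(b)+P_X(y+z+b)-\frac2{|G|}\Big).\tag{26}$$

This is positive near $P_0$. Summing over $b$ gives the source law, and summing over $y$ gives $P_Z(z)P_B(b)$. Summing over $y+z+b=v$ gives $P_X(v)$. Hence condition 1 holds.

As $P\to P_0$, the channel $\mathsf K$ tends to an invertible convolution. Thus there is a fixed $c_0\in(0,1]$ such that $\|d\mathsf K\|_1\ge c_0\|d\|_1$ for all vectors $d$ and all $P$ near $P_0$, in both extensions. Put $d=\rho-P_X$. In nats, Pinsker's inequality and the $\chi^2$ bound give

$$D(\rho\mathsf K\|P_X\mathsf K)\ge\tfrac12c_0^2\|d\|_1^2,\qquad D(\rho\|P_X)\le2|G|\,\|d\|_1^2.$$

So (25) holds with $\tau=c_0^2/(4|G|)$. Fix $t=\tau/3$, $\kappa=1$, and $\sigma=\min\{t/32,(P_0)_{\min}/2\}$.

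The limit of (26) has full support and makes $Y,Z,B$ independent, with $Y$ and $B$ uniform. In that limit, $B$ is independent of $V$, $Z$ is independent of $X$, and $(X',Y)$ is uniform. Hence $\eta_0$ and the least weakness parameters in conditions 3 and 4 all tend to zero.

For condition 5, choose

$$\Pr(\mathcal G|X'=x,Y=y)=\frac{\min_{x_0,y_0}P_{X'Y}(x_0,y_0)}{P_{X'Y}(x,y)}.$$

This tends to one, and $(X',Y)$ is uniform given $\mathcal G$. Since $\tau$, $t$ and $k$ are fixed, all six conditions and (16) hold near $P_0$. Lemma 7 completes the proof. ∎

*Proof of Theorem 2:* Implied constants depend only on $G$ and $\beta$. Since $P_{\min}\le\delta$, condition (5) forces $\delta\le C^{-3}$. By taking $C$ large, we may assume that $\delta$ is as small as needed. Put $c=15\delta^{1/3}/\beta$.

A Neumann series gives a law $P_B=P_X+O(\delta)$ with $P_B*P_Z=P_X$. Also, $Q:=P_{Y|Z=0}=P_X+O(\delta)$. For a law $a$ with $\|a-P_X\|_\infty\le c^{3/2}$, define

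$$\rho_1=\frac{P_B-(1-c)a}c,\qquad\rho_2=\frac{Q-(1-c)a}c.\tag{27}$$

Both equal $P_X+O(\sqrt c)$, so they are laws with entries at least $\beta/2$.

Draw $A\sim a$ and $Z\sim P_Z$ independently. With independent randomness, generate $B$ and $Y$ as follows.

- Let $B=A$ with probability $1-c$, and otherwise draw $B$ from $\rho_1$.
- If $Z=0$, let $Y=A$ with probability $1-c$, and otherwise draw $Y$ from $\rho_2$.
- If $Z=z\ne0$, draw $Y$ from $P_{Y|Z=z}$.

Then $(Y+Z,Y)\sim P$, the pair $(A,B)$ is independent of $Z$, and $X'\sim P_X$.

We choose $a$ so that $V\sim P_X$ as well. Let $\check a$ be the law of $-A$, and let $v_a$ be the law of $V$ given $Z\ne0$. The law of $V$ is

$$(1-\delta)\big[(1-c)(P_B+Q)-(1-c)^2a+c^2\rho_1*\rho_2*\check a\big]+\delta v_a.$$

It equals $P_X$ exactly when $a$ is a fixed point of

$$\Phi(a)=\frac1{(1-c)^2}\Big[(1-c)(P_B+Q)+c^2\rho_1*\rho_2*\check a-\frac{P_X-\delta v_a}{1-\delta}\Big].\tag{28}$$

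The map $\Phi$ is continuous, its values have total mass one, and $\Phi(a)=P_X+O(c^2)$ uniformly in $a$. It therefore maps our compact convex set of laws into itself. Brouwer's theorem supplies a fixed point, which gives condition 1.

Choose the parameters

$$t=\frac{c\beta}{12},\quad\tau=1-t,\quad\eta=\frac{8\delta}{(c\beta)^2},\quad\kappa=\frac{2c+3\delta}\beta,\quad\eta_0=\frac\delta\beta,\quad\sigma=P_{\min}.$$

By considering only the event $Z=0$, we see that every entry of $P_{X'|A}$, $P_{Y|AB}$ and $P_{V|AB}$ is at least $c\beta/4=3t$. Bayes' rule then gives condition 3. Similarly, every entry of $P_{X'Y|A}$ is at least $(c\beta)^2/8$. Therefore

$$\Pr(Z\ne0|A,B,Y)\le\eta,\qquad\Pr(Z\ne0|A,X',Y)\le\eta.$$

These inequalities give condition 4, and condition 5 with $\mathcal G=\{Z=0\}$. Condition 6 follows from $\Pr(B\ne A)\le c$ and $\Pr(Y\ne A)\le c+\delta$. The choice of $\eta_0$ is valid because $\Pr(Z\ne0|X)$ and $\Pr(Z\ne0|Y)$ are at most $\delta/\beta$.

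For condition 2, note that $\mathsf K$ is within $O(\delta)$ of the identity. Let

$$\Psi(\rho)=D(\rho\|P_X)-D(\rho\mathsf K\|P_X\mathsf K).$$

On the set $\|\rho-P_X\|_\infty\le\beta/2$, the Hessian of $\Psi$ is $O(\delta)$. Both $\Psi$ and its derivative along the simplex vanish at $P_X$, so Pinsker's inequality gives $\Psi(\rho)=O(\delta)D(\rho\|P_X)$ there. Outside this set, $D(\rho\|P_X)$ is bounded below by a positive constant, while continuity of entropy gives $\Psi(\rho)=O(\delta\log(1/\delta))$. Since $t=\frac54\delta^{1/3}$, inequality (25) holds for small $\delta$.

Finally, $\eta=\frac8{225}\delta^{1/3}\le t/32$ and $2\eta_0+\sigma=O(\delta)$, so $\xi\le t/16$. Moreover $k+1=O(\delta^{1/3}/P_{\min})$, and hence

$$32(k+1)\eta_0/\tau=O(\delta^{4/3}/P_{\min}).$$

For large $C$, Lemma 7 applies. ∎

*Proof of Theorem 3:* The cut-set bound gives $R_1,R_2\ge H(Z)$. Since the region is closed, $R_\Sigma=2H(Z)$ exactly when $(H(Z),H(Z))$ is achievable. In view of Lemma 1, we need only derive (7) from the achievability of this pair.

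Here $\eta_0=0$, so (12) gives $s=o(n)$. Let $W$ and $W'$ be any two uniform variables. Apply Lemma 6 with a fixed small $\sigma$ and $k=\lceil1/\sigma\rceil$. Removing the side information costs at most $\sigma n\log|G|$. Since $\sigma$ can be arbitrarily small,

$$H(f(\mathbf W')|f(\mathbf W),\mathbf W'-\mathbf W)=o(n).\tag{29}$$

For independent uniform $W_1$ and $W_2$, (10) and (29) give

$$H(f(\mathbf W_1+\mathbf W_2)|f(\mathbf W_1),f(\mathbf W_2))=o(n).\tag{30}$$

Let $N$ be any $G$-valued variable, and let $B,B'$ be uniform dithers, independent of each other and of $N$. We claim that for each fixed $j\ge1$,

$$H(f(\mathbf B+j\mathbf N)|f(\mathbf B'+\mathbf N),\mathbf B,\mathbf B')=o(n).\tag{31}$$

The case $j=1$ is (29). For the induction step, condition also on fresh dithers $\mathbf B_1,\mathbf B_2$, which does not change the entropy in question. Up to entropy $o(n)$, the cases $j$ and $1$ recover $f(\mathbf B_1+j\mathbf N)$ and $f(\mathbf B_2+\mathbf N)$. Their arguments are independent and uniform, so (30) recovers $f(\mathbf B_1+\mathbf B_2+(j+1)\mathbf N)$. Then (29) recovers $f(\mathbf B+(j+1)\mathbf N)$. This proves (31).

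Let $U$ be uniform and independent of the dithers, and define

$$h_i=H(f(\mathbf B+p^i\mathbf U)|\mathbf B)=H(f(\mathbf X)|\mathbf X\bmod p^i).$$

Then $h_0=H(M_1)$, $h_r=0$, and

$$h_i-h_{i+1}=I(f(\mathbf B+p^i\mathbf U);\mathbf U\bmod p\,|\,\mathbf B).$$

Applying (31) with $N=p^iU$ and $j=p$ shows that

$$h_{i+1}-h_{i+2}\le h_i-h_{i+1}+o(n),\qquad 0\le i\le r-2.$$

Thus $(h_i)$ is convex up to $o(n)$, and $h_i\le(1-i/r)nH(Z)+o(n)$. On the other hand,

$$nH(Z|Z\bmod p^i)=H(\mathbf Z|\mathbf Y,\mathbf Z\bmod p^i)\le H(M_1|\mathbf Y,\mathbf Z\bmod p^i)+\nu\le h_i+\nu.$$

Combining these two bounds gives (7). ∎

## VI. CONCLUSION

We have shown that linear coding attains the exact minimum sum rate of the Körner–Marton problem, over every finite field, on open sets of asymmetric sources. These include nearly symmetric sources and strongly correlated sources with biased marginals. For doubly symmetric sources of full support modulo a prime power, the sum rate $2H(Z)$ is attainable exactly when group codes attain it.

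The sum rate for general sources remains open. So do the most unequal weights in (4), and strongly correlated sources with zero entries, to which Lemma 6 does not apply.
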